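\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\cl}[1]{\textnormal{\textsf{#1}}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\goal}{\operatorname{goal}}
\newcommand{\blocks}{\operatorname{blocks}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Sel}{\mathit{Sel}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Mem}{\mathcal{M}}

\title{Resolution Length is NEXP-Complete:\\
Limits of Interactive Certification for UNSAT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
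\maketitle

\begin{abstract}
Interactive proofs allow a polynomial-time verifier to check that a formula is
unsatisfiable without reading an exponentially long certificate. Czerner,
Esparza, Krasotin and Krauss gave a protocol that certifies runs of the
Davis-Putnam procedure with polynomial overhead for the prover. They asked
whether this extends to stronger algorithms, up to conflict-driven clause
learning (CDCL).

We prove that deciding whether a CNF formula has a resolution refutation of
length at most $M$, with $M$ in binary, is \cl{NEXP}-complete. Moreover, for
every $\eps>0$ it is \cl{EXP}-hard to distinguish formulas of size $N$ that have
a refutation of length $2^{N^\eps}$ and width $N^\eps$ from formulas that need
length $2^{N^{1/4}}$. So, unless $\cl{EXP}=\cl{PSPACE}$, no single prover, however
powerful, can certify the approximate length of a refutation, or the
time-bounded runs of CDCL with random decisions.

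The same construction gives an unconditional exponential trade-off. For every
constant $d$ there are formulas with refutations of polynomial length for which
every refutation of clause space or depth at most $N^d$ has length
$2^{N^{1/6}}$. Our results do not exclude protocols that prove unsatisfiability
while asserting nothing about the run of the solver.
\end{abstract}

\section{Introduction}

A solver that declares a formula unsatisfiable is expected to back up its
answer. The standard evidence is a resolution refutation, or a proof in a
related format, and it can be exponentially longer than the formula.
Interactive proofs offer an alternative. Since
$\cl{IP}=\cl{PSPACE}$~\cite{LFKN,Shamir}, unsatisfiability has a protocol in which
a randomised Verifier questions an untrusted Prover and runs in time polynomial
in the formula alone.

The obstacle is the running time of Prover. Couillard, Czerner, Esparza and
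Majumdar~\cite{CCEM} and Czerner, Esparza, Krasotin and Krauss~\cite{CEKK}
therefore look for protocols that are \emph{competitive} with a given algorithm:
Prover may be slower than the algorithm only by a factor polynomial in the size
of the formula. The first paper achieves this for a BDD algorithm, and the second
for Davis-Putnam resolution. The second paper leaves open whether the approach
reaches stronger forms of resolution and, in the end, CDCL.

Arbitrary refutations have since been handled by changing the model, either by
using two provers~\cite{CKPE} or by assuming that a dishonest Prover is
computationally bounded~\cite{STARK}. For one prover and unconditional
soundness, the general tools apply to computations of small depth~\cite{GKR} or
small space~\cite{RRR}. The best known bound for time $T$ and space $S$ gives
Verifier time $\poly(S,2^{\sqrt{\log T}})$~\cite{CHKX}. These unconditional
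single-prover protocols all work by certifying a computation. In the
Davis-Putnam protocol, for example, Verifier becomes convinced of a statement
about the last formula computed by the procedure. In this paper we show that
this approach cannot be extended to general resolution.

Our main result determines the complexity of the following problem: given a
formula $\varphi$ and a number $M$ in binary, does $\varphi$ have a refutation of
length at most $M$? We prove that it is \cl{NEXP}-complete
(Theorem~\ref{thm:nexp}). For $M$ in unary the problem is
\cl{NP}-complete~\cite{Iwama} and hard to approximate~\cite{ABMP,AM}. For $M$ in
binary we know of no earlier proof even of \cl{EXP}-hardness. It follows that one
prover cannot vouch for the length of a refutation unless
$\cl{NEXP}=\cl{PSPACE}$, whereas two provers can~\cite{BFL}.

We then show that the problem stays \cl{EXP}-hard when the gap between the two
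cases is as large as $2^{N^\eps}$ versus $2^{N^{1/4}}$, where $N$ is the size of
the formula, and when the short refutation is also narrow
(Theorem~\ref{thm:exp}). The closest earlier result is due to
Berkholz~\cite{Berkholz}, who proved that deciding the exact width is
\cl{EXP}-complete. Our gap is wide enough to absorb the details of the solver.
Unless $\cl{EXP}=\cl{PSPACE}$, no protocol certifies the time-bounded runs of any
resolution-based solver that finds narrow refutations reasonably fast
(Corollary~\ref{cor:cdcl}). CDCL with random decisions is such a
solver~\cite{AFT}.

One might hope to replace CDCL by a comparably fast solver of small depth or
small space, to which the general tools apply. For resolution-based solvers we
rule this out unconditionally. For every $d$ we give 7-CNF formulas with
refutations of polynomial length for which clause space $N^d$, or depth $N^d$,
forces length $2^{N^{1/6}}$ (Theorem~\ref{thm:tradeoff}). Trade-offs for space
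larger than the formula were proved by Beame, Beck and Impagliazzo~\cite{BBI} and
by Beck, Nordstr\"om and Tang~\cite{BNT}, with a quasi-polynomial increase in
length. To our knowledge ours is the first with an exponential increase.
Trade-offs for depth larger than the formula are due to de Rezende et
al.~\cite{dRFJNP} and G\"o\"os et al.~\cite{GMRS}. The latter have an exponential
lower bound, against a quasi-polynomial upper bound.

All three theorems use one construction. It turns a game with exponentially many
positions into a formula of polynomial size, whose shortest refutation has,
up to a polynomial factor, as many clauses as the smallest winning strategy has
positions. This is a form of hardness condensation in the sense of
Razborov~\cite{Razborov}. Formulas made of blocks and pointers, and their
analysis by a random restriction followed by an adversary argument, come from
Atserias and M\"uller~\cite{AM} and de Rezende et al.~\cite{dRGNPRS}. Forcing a
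refutation to carry many bits along a chain of pointers is the idea behind
coloured polynomial local search~\cite{KST,Thapen}. We reuse the same blocks
cyclically for exponentially many moves, and we insert long chains that force
every position of the strategy to be written out in some clause. The latter is
what makes the bound tight enough for \cl{NEXP}-hardness.

In one respect we fall short of a full answer to the question of~\cite{CEKK}. The
formulas without short refutations in our reductions are in general still
unsatisfiable. So we do not exclude a competitive protocol that proves
unsatisfiability and nothing else. We show that such a protocol could not
certify the run of the solver, or the length of its refutation, even
approximately.

Sections~\ref{sec:prelim} and~\ref{sec:ip} fix notation and define what it means
to certify refutations and runs. Section~\ref{sec:games} introduces games and
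their formulas, and Section~\ref{sec:length} bounds the length of their
refutations. Section~\ref{sec:hard} contains the hardness results,
Section~\ref{sec:tradeoff} the trade-off, and Section~\ref{sec:concl} our
conclusions.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Formulas and resolution.}
A clause is a set of literals, and a formula is a set of clauses, its
\emph{axioms}. The size $|\varphi|$ is the number of occurrences of literals. For
a vector $Y$ of variables and a string $a$, we write $[Y\ne a]$ for the clause
over $Y$ that is false exactly when $Y=a$. Logarithms are binary.

The \emph{resolvent} of $C\vee z$ and $C'\vee\neg z$ on the \emph{pivot} $z$ is
$C\vee C'$. A \emph{refutation} is a list of clauses that ends with the empty
clause, in which every clause is an axiom or the resolvent of two earlier ones.
Its \emph{length} is the number of clauses, its \emph{width} is the size of its
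largest clause, and its \emph{depth} is the largest number of resolution steps on
a path from an axiom to the empty clause. We write $\len(\varphi)$ for the least
length of a refutation, with $\len(\varphi)=\infty$ if $\varphi$ is satisfiable. In
upper bounds we freely add literals to derived clauses, since such steps can be
removed without increasing length or width.

\paragraph{Clause space.}
To measure space, we view a refutation as a sequence of sets of clauses
$\Mem_0=\emptyset,\Mem_1,\dots$, the last of which contains the empty clause. Each
step adds an axiom, adds the resolvent of two clauses of the current set, or
deletes a clause. The length is the number of additions, and the \emph{space} is
the largest $|\Mem_t|$. A refutation of depth $D$ can be carried out in space
$D+2$, with no new clauses, by deriving the two premises of each clause
recursively, one after the other.

\paragraph{Two-prover games.}
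We use the following combination of the theorem of Feige and Lov\'asz~\cite{FL}
with parallel repetition~\cite{Raz}.

\begin{thm}\label{thm:mip}
Let $A\in\cl{NEXP}$ and $\eps>0$. From an input $x$ one can compute in polynomial
time numbers $r\ge|x|$ and $\lambda$ in unary, and circuits $q_1,q_2,V$, with the
following property. For functions $\alpha_1,\alpha_2$ from questions to
$\bits^\lambda$, consider the probability over $\omega\in\bits^r$ that
$V(\omega,\alpha_1(q_1(\omega)),\alpha_2(q_2(\omega)))$ accepts. If $x\in A$, it is
$1$ for some $\alpha_1,\alpha_2$. If $x\notin A$, it is at most $2^{-r^{1-\eps}}$
for all $\alpha_1,\alpha_2$.
\end{thm}

Indeed, \cite{FL} gives such a game with error at most $1/2$ and polynomial
parameters $r_0\ge|x|$ and $\lambda_0$. By~\cite{Raz}, its $k$-fold repetition has
error at most $2^{-\gamma k/\lambda_0}$ for an absolute constant $\gamma>0$. It
suffices to take $k\ge(r_0\lambda_0/\gamma)^{1/\eps}$.

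\section{Interactive Proof Systems}\label{sec:ip}

A \emph{protocol} for a promise problem is given by a randomised polynomial-time
Verifier who exchanges messages with one Prover. On yes-instances some Prover
makes Verifier accept with probability at least $2/3$. On no-instances no Prover
achieves more than $1/3$. We put no bound on the time of Prover, so our negative
results apply in particular to competitive protocols. The optimal acceptance
probability can be computed in polynomial space~\cite{Shamir}. Hence a protocol
for a problem that is hard for a class $\mathcal C$ implies
$\mathcal C\subseteq\cl{PSPACE}$.

\subsection{Certifying refutations and runs}

\begin{defi}
Let $g(M)\ge M$. A protocol \emph{certifies refutations up to $g$} if its inputs
are pairs $(\varphi,M)$ with $M$ in binary, its yes-instances are those with
$\len(\varphi)\le M$, and its no-instances are those with $\len(\varphi)>g(M)$.
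\end{defi}

\begin{defi}
A protocol \emph{certifies the runs} of a randomised solver if its inputs are
pairs $(\varphi,t)$ with $t$ in binary, its yes-instances are those where the
solver refutes $\varphi$ within $t$ steps with probability at least $1/2$, and
its no-instances are those where no run does so.
\end{defi}

\begin{defi}
A solver is \emph{resolution-based} if, whenever it refutes $\varphi$ in $t$
steps, $\len(\varphi)\le\poly(t,|\varphi|)$. It is \emph{width-efficient} if there
is a constant $e\ge1$ such that it refutes every formula $\varphi$ that has a
refutation of width $k$ within $2^{(k\log|\varphi|)^e}$ steps, with probability at
least $1/2$.
\end{defi}

\begin{exa}\label{exa:cdcl}
CDCL without preprocessing is resolution-based, whatever its
heuristics~\cite{BKS}. Consider CDCL with uniformly random decisions, an asserting
learning scheme, a restart after each conflict, and no clause deletion. Atserias,
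Fichte and Thurley~\cite{AFT} show that it needs only $|\varphi|^{O(k)}$ conflicts,
with probability at least $1/2$, if $\varphi$ has a refutation of width $k$. So it
is width-efficient, and so is every solver that is at most quasi-polynomially
slower.
\end{exa}

\section{Games and Their Formulas}\label{sec:games}

\begin{defi}
A \emph{game} $G$ consists of a start position $s\in\bits^n$ and a Boolean circuit
with gates of fan-in at most two. The circuit takes a position $x\in\bits^n$ and a
bit $c$. It outputs, at distinct gates, a bit $\goal(x)$ that does not depend on
$c$, and two positions $f(x,c,0)$ and $f(x,c,1)$. We write $m$ for its number of
inputs and gates.

A \emph{winning sequence} is a list of positions that contains $s$ and in which
every position $x$ is a goal or has the following property: for each $c$ there is
a $b$ such that $f(x,c,b)$ occurs earlier in the list. The least length of a
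winning sequence is $\cost(G)$, with $\cost(G)=\infty$ if there is none.
\end{defi}

In each round of the game, Adversary picks $c$, Refuter picks $b$, and the play
moves from $x$ to $f(x,c,b)$. Refuter can force the play to reach a goal if and
only if $\cost(G)$ is finite, and then $\cost(G)\le2^n$.

A position is \emph{odd} if it has an odd number of ones. A game is
\emph{guarded} if no odd position is a goal and $f(x,c,b)=x$ for every odd $x$.
By appending a parity bit to the positions, any game can be made guarded without
changing its cost and with $O(m)$ further gates.

\paragraph{Blocks.}
Fix a game $G$ and a power of two $K\ge16$. We first define a 3-CNF formula
$\Psi$. Its variables are partitioned into \emph{blocks} $(\ell,k)$, where
$0\le k<K$ and the \emph{level} $\ell$ is taken modulo $K$. The blocks of level
$0$ are \emph{move blocks}, the others are \emph{copy blocks}, and $(0,0)$ is the
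\emph{root}. Every block $B$ has a vector $X_B$ of $n$ variables, its
\emph{content}.
\begin{itemize}
\item A copy block has one pointer $P_{B,0}$. Its \emph{output} $Y_{B,0}$ is $X_B$
itself.
\item A move block has two pointers $P_{B,0},P_{B,1}$, a variable for the bit $c$,
and a variable for each gate of the circuit of $G$, applied to $X_B$ and $c$. Its
output $Y_{B,b}$ consists of the gates that compute $f(X_B,c,b)$.
\end{itemize}
A pointer consists of $\log K$ variables and names a block of the next level. It
comes with a decoder, whose gates also belong to the block: for each nonempty
string of at most $\log K$ bits, a gate tests whether the pointer begins with that
string, using one pointer bit and the gate for the preceding prefix. The gate
that tests $P_{B,b}=k$ is called $D_{B,b,k}$. The axioms of $\Psi$ are:
\begin{enumerate}[label=(A\arabic*)]
\item for each gate and each assignment to its inputs, a clause stating that this
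assignment forces the correct value;
\item for each move block, the unit clause stating that its goal gate is false;
\item for each pointer $P_{B,b}$, each block $B'=(\ell+1,k)$ on the level after
that of $B$, and each $i\le n$, two clauses expressing
$D_{B,b,k}\to(X_{B',i}=Y_{B,b,i})$;
\item unit clauses stating that the root has content $s$.
\end{enumerate}

\begin{exa}
Let the positions be $n$-bit counters, let every move add one, let $s=0$, and let
the largest value be the only goal. Then $\Psi$ claims that some block holds $0$,
that following pointers around the $K$ levels always increments the content, and
that no move block holds the largest value. One can refute this by counting
through all $2^n$ values. If $2^n>K$, the claim is also false because the $K$ move
blocks cannot hold that many values. The next step makes this second argument
expensive.
\end{exa}

\paragraph{Selectors.}
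The formula $\Phi(G,K)$ has, for each block $B$, four copies of the variables of
$B$ and a two-bit \emph{selector} $\Sel_B$. We mark copy $j$ by a superscript.
Every axiom of $\Psi$ involves at most two blocks. For each choice of a copy $j_B$
for each of these blocks $B$, the formula $\Phi(G,K)$ contains the axiom written
in the chosen copies, together with the literals of $[\Sel_B\ne j_B]$. So
$\Phi(G,K)$ is a 7-CNF formula, it is computable in time polynomial in $K$ and
$m$, and
\begin{equation}\label{eq:size}
|\Phi(G,K)|=\Theta(K^3n+Km).
\end{equation}

\section{The Length of Refutations of Game Formulas}\label{sec:length}

\begin{thm}\label{thm:main}
Let $G$ be a game and let $K\ge16$ be a power of two.
\begin{enumerate}[label=(\alph*)]
\item If $\cost(G)$ is finite, then $\Phi(G,K)$ has a refutation of length
$O(K^4m\cdot\cost(G))$ and width at most $m+\log K+4$.
\item If $G$ is guarded and $\Phi(G,K)$ has a refutation of length $L\le2^{K/4}$,
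then $\cost(G)\le L$.
\end{enumerate}
\end{thm}

We first construct the short refutation. Then we develop two tools for lower
bounds, which are used again in Section~\ref{sec:tradeoff}, and derive part~(b).

\subsection{From winning sequences to refutations}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
We use two standard derivations. First, from the clauses $C\vee[Y\ne a]$ for all
$a\in\bits^k$ one derives $C$ in fewer than $2^k$ steps; we say that $Y$ is
\emph{eliminated}. Second, suppose that some literals of a clause are over the
gates of a circuit, and are false when the circuit is evaluated on input $a$.
Resolving with the matching axioms (A1), in reverse topological order, replaces
them by literals of $[\text{inputs}\ne a]$ and selector literals, in at most one
step per gate. We call this \emph{unfolding}.

A position $x$ is \emph{excluded at level $\ell$} once we have derived
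$[\Sel_B\ne j]\vee[X_B^j\ne x]$ for all blocks $B$ of level $\ell$ and all $j$.
Suppose that $y$ is excluded at level $\ell+1$, and fix a block $B$ of level
$\ell$, a copy $j$, and a pointer $b$ of $B$. For each $B'=(\ell+1,k)$ and each
$j'$, resolve the clause that excludes $y$ from copy $j'$ of $B'$ with $n$ axioms
(A3). This yields
\[
[\Sel_B\ne j]\vee\neg D^j_{B,b,k}\vee[\Sel_{B'}\ne j']\vee[Y^j_{B,b}\ne y].
\]
Eliminate $\Sel_{B'}$, unfold $D^j_{B,b,k}$ into $[P^j_{B,b}\ne k]$, and eliminate
the pointer. After $O(K(n+\log K))$ steps in total we have
\begin{equation}\label{eq:out}
[\Sel_B\ne j]\vee[Y^j_{B,b}\ne y].
\end{equation}
The output of a copy block is its content. So a position that is excluded at
level $0$ can be excluded at levels $K-1,\dots,1$ in turn, in $O(K^4n)$ steps.

We now exclude the positions of a winning sequence at all levels, in order. Let
$x$ be the next one, and fix a move block $B$, a copy $j$, and a bit $c$. If $x$
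is a goal, we start from the axiom (A2). Otherwise some $y=f(x,c,b)$ is already
excluded at level $1$, and we start from~\eqref{eq:out}. In both cases, unfolding
on input $(x,c)$ gives a clause stating that $\Sel_B\ne j$, or $X_B^j\ne x$, or the
choice bit differs from $c$. Eliminating the choice bit, for all $B$ and $j$,
excludes $x$ at level $0$.

Each position costs $O(K^4m)$ steps. Once $s$ is excluded, we resolve with (A4) and
eliminate the selector of the root to get the empty clause. No clause has more
than $m+\log K+4$ literals.
\end{proof}

\subsection{Restrictions and states}

\subsubsection*{Restrictions.}
A \emph{restriction} $\rho$ assigns values to all selectors and, in each block, to
all variables of the three copies that are not selected. We identify the selected
copies with the variables of $\Psi$. Then each axiom of $\Phi(G,K)$ is either
satisfied by $\rho$ or becomes an axiom of $\Psi$. A clause \emph{survives} if
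$\rho$ satisfies none of its literals. For a surviving clause $C$, let
$\blocks(C)$ be the set of blocks whose selected copy has a variable in $C$.

\begin{lem}\label{lem:restrict}
For every list of $L$ clauses there is a restriction such that the sum of
$2^{|\blocks(C)|}$ over the surviving clauses $C$ of the list is at most $L$.
\end{lem}

\begin{proof}
Choose $\rho$ uniformly at random and fix $C$. The contribution of $C$ to the sum
is a product of independent factors, one for each block $B$. The factor is $0$ if
$\rho$ satisfies a literal of $C$ that belongs to $B$. Otherwise it is $2$ if $C$
mentions the selected copy of $B$, and $1$ if not.

Suppose that $C$ mentions $k$ copies of $B$. If $k=0$, the factor is at most $1$.
If $k\ge1$, each mentioned copy that is not selected satisfies $C$ with
probability at least $1/2$, so the expected factor is at most
\[
\tfrac k4\cdot2\cdot2^{-(k-1)}+\bigl(1-\tfrac k4\bigr)2^{-k}
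\le\tfrac12+\tfrac38<1 .
\]
Hence every clause contributes at most $1$ in expectation.
\end{proof}

In particular, if $L\le2^{K/4}$, then every surviving clause satisfies
$|\blocks(C)|\le K/4$. We call such a list \emph{narrow} under $\rho$.

\subsubsection*{States.}
Fix a restriction $\rho$. A \emph{state} gives values to all variables of some
blocks of $\Psi$, the \emph{assigned} blocks. Each pointer of an assigned block
defines a \emph{link} to a block of the next level. A block is \emph{active} if it
is assigned, is the target of a link, or is the root. The state also gives a
content to each active block that is not assigned. We require:
\begin{enumerate}[label=(S\arabic*)]
\item the root has content $s$ and is not the target of a link, and no two links
have the same target;
\item all gates of assigned blocks have their correct values, and no assigned move
block has a goal as its content;
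\item the content of the target of a link equals the corresponding output of its
source.
\end{enumerate}
A state is a \emph{witness} for a clause $C$ if its assigned blocks are exactly
$\blocks(C)$ and, together with $\rho$, it falsifies $C$. The state in which only
the root is active and no block is assigned is a witness for the empty clause.

There are two operations on states. To \emph{release} a block, we make it
unassigned, delete its outgoing links, and forget the contents of the blocks that
cease to be active. To \emph{assign} a block $B$, we first give it a content of our
choice if it is inactive. If $B$ is a move block, its content must not be a goal,
and we choose its bit $c$. We then direct the pointers of $B$ to distinct inactive
blocks of the next level, evaluate all gates, and give the new targets the
contents required by (S3). If at most $K/4$ blocks were assigned before, then at
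most $3K/4+1\le K-2$ were active, so enough inactive blocks exist. Both operations
preserve (S1)--(S3).

\begin{lem}\label{lem:step}
Let $\sigma$ be a witness for a clause $C$ with $|\blocks(C)|\le K/4$. Then $C$ is
not an axiom. If $C$ is the resolvent of $C_0$ and $C_1$, then assigning at most
one block, in any permitted way, and then releasing some blocks turns $\sigma$ into
a witness for $C_0$ or for $C_1$.
\end{lem}

\begin{proof}
By (S1)--(S3), a state satisfies every axiom of $\Psi$ whose blocks are all
assigned. This proves the first claim. For the second, if neither $\rho$ nor
$\sigma$ gives the pivot a value, we assign the block of the pivot. Now one premise
is falsified, and we release the blocks that it does not mention.
\end{proof}

Lemma~\ref{lem:step} needs a permitted way to assign the block, that is, the block
must not be an active move block whose content is a goal. The invariants below
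guarantee this.

\subsection{From refutations to winning sequences}

The idea is that a refutation must pass every position that it uses through
$K-1$ copy blocks, and it cannot remember the whole chain. If it ever drops the
beginning of the chain without knowing all bits of the position, we flip an
unknown bit. The position becomes odd, and so useless to Refuter.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Fix a refutation of length $L\le2^{K/4}$ and a restriction given by
Lemma~\ref{lem:restrict}. Let $C$ be a surviving clause and let
$\mathcal S\subseteq\blocks(C)$ be nonempty. The pair $(C,\mathcal S)$
\emph{spells} $u\in\bits^n$ if
\begin{itemize}
\item for each $i\le n$, the clause $C$ mentions $X_{B,i}$ for some
$B\in\mathcal S$, and
\item every literal of $C$ over a variable $X_{B,i}$ with $B\in\mathcal S$ is false
when $X_{B,i}=u_i$.
\end{itemize}
A pair spells at most one string. Let $U$ consist of $s$ and all strings spelled
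by clauses of the refutation. Then
$|U|\le1+\sum_C(2^{|\blocks(C)|}-1)\le L$, where $C$ ranges over the surviving
clauses.

Let $W$ be the least subset of $U$ that contains every $x\in U$ that is a goal or
satisfies $\forall c\,\exists b\colon f(x,c,b)\in W$. If $s\in W$, then listing $W$
in order of entry gives a winning sequence of length at most $L$. So we assume
$s\notin W$ and derive a contradiction.

Since $G$ is guarded, $W$ contains no odd position. Call a position \emph{safe} if
it is odd or lies in $U\setminus W$. Then $s$ is safe. A safe position $x$ is not a
goal, and there is a $c$ such that neither $f(x,c,0)$ nor $f(x,c,1)$ lies in $W$.

In a state, the links that leave copy blocks partition the active blocks into
paths, which we call \emph{segments}. All blocks of a segment have the same
content. A segment is \emph{anchored} if its first block is the target of a link,
necessarily from a move block, and \emph{loose} otherwise. Our states will have at
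most $K/4+1$ assigned blocks. An anchored segment then starts at level $1$ and has
at most $K/4$ links, so it consists of copy blocks only. In particular, every
active move block lies in a loose segment.

We walk from the empty clause towards the axioms by Lemma~\ref{lem:step}, keeping
a witness for the current clause that satisfies the following invariant:
\begin{center}
\emph{no active block has its content in $W$, and loose segments have safe
contents.}
\end{center}
The invariant holds initially. Consider one step, leading to a premise $C'$.

\smallskip\noindent\textbf{Assigning.}
If the block $B$ to be assigned is inactive, we give it an odd content. If $B$ is a
copy block, assigning it extends its segment by a block with the same content. If
$B$ is a move block, its content is safe, and we choose $c$ so that both outputs lie
outside $W$. The two targets form new anchored segments. The invariant is
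preserved.

\smallskip\noindent\textbf{Releasing.}
Releasing blocks can cut a segment into pieces and can remove anchors. The
invariant can only fail at a loose segment that was part of an anchored one. Such a
segment consists of copy blocks, and its content $u$ is not in $W$. Suppose that $u$
is not safe. Then $u$ is not odd and $u\notin U$.

Let $\mathcal S\subseteq\blocks(C')$ be the set of assigned blocks of the segment.
It contains the first block, which is active but is neither the root nor a target.
The state falsifies $C'$, and yet $(C',\mathcal S)$ does not spell $u$. So there is
an $i$ such that $C'$ mentions $X_{B,i}$ for no $B\in\mathcal S$. We flip bit $i$ of
the content of every block of the segment. No link enters or leaves the segment,
and no gate of a copy block depends on its content, so the result is a state. It is
still a witness for $C'$, and the segment now has an odd content. Doing this for
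each such segment restores the invariant.

\smallskip
The walk ends at an axiom for which we have a witness. This contradicts
Lemma~\ref{lem:step}.
\end{proof}

\section{Hardness of Resolution Length}\label{sec:hard}

In the reductions below we ignore finitely many short inputs, which can be handled
by table lookup.

\subsection{NEXP-completeness}

\begin{thm}\label{thm:nexp}
Deciding whether $\len(\varphi)\le M$, for $M$ in binary, is \cl{NEXP}-complete.
For every $\eps\in(0,1)$ it is \cl{NEXP}-hard, for 7-CNF formulas, to distinguish
$\len(\varphi)\le M$ from $\len(\varphi)>M\cdot2^{(\log M)^{1-\eps}}$.
\end{thm}

The game used in the proof is a succinct version of the reduction from label cover
to minimum proof length in~\cite{ABMP}. Refuter has to supply answers for a
two-prover game, and pays for every distinct answer that he gives to a question.

\begin{proof}
For membership, guess and check a list of at most $M$ clauses.

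For hardness, let $A\in\cl{NEXP}$ and let $x$ be an input. Take
$r,\lambda,q_1,q_2,V$ from Theorem~\ref{thm:mip}, with error
$\delta=2^{-r^{1-\eps/2}}$. We define a game $G$ in which the players write strings
one bit per round, and the bit of the other player is ignored. A position records
the phase and the strings written so far.
\begin{enumerate}
\item Adversary writes $\omega\in\bits^r$.
\item Refuter writes $a_1,a_2\in\bits^\lambda$. If $V(\omega,a_1,a_2)$ rejects, the
play stays forever at this position, which is not a goal.
\item Adversary picks $i\in\{1,2\}$. Everything is erased except the \emph{triple}
$(i,q_i(\omega),a_i)$.
\item Adversary writes $\omega'\in\bits^r$. If $q_i(\omega')$ differs from the
question in the triple, the position is a goal.
\item Otherwise Adversary writes $r$ more bits, and then the position is a goal.
\end{enumerate}
The circuit of $G$ can be computed in polynomial time, and we make $G$ guarded.

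\smallskip\noindent\textbf{Case $x\in A$.}
Let Refuter answer according to functions $\alpha_1,\alpha_2$ that are always
accepted. Every play reaches a goal, so the reachable positions, listed from late
to early, form a winning sequence. Phases 1 and 2 contribute $O(\lambda2^r)$
positions. There are at most $2\cdot2^r$ triples, and each contributes $O(2^r)$
positions in phase 4. Each pair $(i,\omega')$ matches exactly one triple, and
contributes $O(2^r)$ positions in phase 5. Hence $\cost(G)=O(\lambda4^r)$.

\smallskip\noindent\textbf{Case $x\notin A$.}
Consider a winning sequence, and let $Z_i(q)$ be the set of answers $a$ such that
the triple $(i,q,a)$ occurs in it. Outside phase 2 the sequence contains all
successors of its non-goal positions, and it contains no rejecting position. So for
each $\omega$ there are $a_1\in Z_1(q_1(\omega))$ and $a_2\in Z_2(q_2(\omega))$ that
$V$ accepts. Put
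\[
z(\omega)=|Z_1(q_1(\omega))|+|Z_2(q_2(\omega))|,\qquad
\bar z=\mathbb E_\omega[z(\omega)].
\]
Choose each $\alpha_i(q)$ uniformly and independently from $Z_i(q)$. For fixed
$\omega$, the answers are accepted with probability at least $4/z(\omega)^2$. By
convexity the overall probability is at least $4/\bar z^2$, and so
$\bar z\ge2/\sqrt\delta$. For each $i$, each $\omega'$ and each
$a\in Z_i(q_i(\omega'))$, the sequence contains $2^r$ final positions of phase 5,
and all of these are distinct. Hence
$\cost(G)\ge4^r\bar z\ge4^r/\sqrt\delta$.

\smallskip
Let $K$ be the least power of two with $K\ge\max\{16,12r\}$, and let
$\varphi=\Phi(G,K)$. If $x\in A$, Theorem~\ref{thm:main}(a) gives
$\len(\varphi)\le M$ for a number $M=4^r\poly(|x|)$ that we can compute. If
$x\notin A$, then $2^{K/4}\ge8^r\ge4^r/\sqrt\delta$, and
Theorem~\ref{thm:main}(b) gives $\len(\varphi)\ge4^r/\sqrt\delta$. Since $r\ge|x|$,
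the ratio of the two bounds is $2^{r^{1-\eps/2}/2-O(\log r)}$. For long inputs
this exceeds $2^{(\log M)^{1-\eps}}$, because $\log M=2r+O(\log r)$.
\end{proof}

\begin{rem}
In this reduction $\log M\ge|\varphi|^{\Omega(1)}$, so the gap exceeds every
polynomial in $|\varphi|$. The hardness therefore carries over to every measure
that agrees with $\len(\varphi)$ up to such a factor. Examples are the number of
steps of a shortest proof by reverse unit propagation, and the least number of
conflicts of CDCL over all choices of decisions and restarts~\cite{BKS,PD}.
\end{rem}

\subsection{EXP-hardness with a large gap}

\begin{thm}\label{thm:exp}
For every $\eps>0$ it is \cl{EXP}-hard to distinguish, among 7-CNF formulas
$\varphi$ of size $N$, those that have a refutation of length at most $2^{N^\eps}$
and width at most $N^\eps$ from those with $\len(\varphi)>2^{N^{1/4}}$.
\end{thm}

\begin{proof}
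We may assume $\eps\le1/2$. Every $A\in\cl{EXP}$ is decided by an alternating
machine with polynomial space and binary branching~\cite{CKS}. For an input $x$,
let the positions of $G$ be the configurations. Adversary's bit selects the
successor at universal configurations, and Refuter's bit selects it at existential
ones. Accepting configurations are goals, and rejecting ones loop. Make $G$
guarded and pad it so that $m\ge|x|$. Then $\cost(G)\le2^n$ if $x\in A$, and
$\cost(G)=\infty$ otherwise.

Let $K$ be the least power of two with $K\ge m^{1/\eps}$, and let
$\varphi=\Phi(G,K)$. By~\eqref{eq:size} we have $N=\Omega(K^3)$ and
$N=O(K^{3.5})$. If $x\in A$, Theorem~\ref{thm:main}(a) gives a refutation of length
$O(K^4m2^n)$ and width $m+\log K+4$. As $n\le m\le K^\eps$, these are at most
$2^{N^\eps}$ and $N^\eps$ for long inputs. If $x\notin A$,
Theorem~\ref{thm:main}(b) gives $\len(\varphi)>2^{K/4}\ge2^{N^{1/4}}$.
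\end{proof}

\subsection{Consequences for interactive certification}

\begin{cor}\label{cor:ref}
If a protocol certifies refutations up to $M\cdot2^{(\log M)^{1-\eps}}$ for some
$\eps\in(0,1)$, then $\cl{NEXP}=\cl{PSPACE}$. If a protocol certifies refutations up
to $2^{(\log M)^d}$ for some constant $d\ge1$, then $\cl{EXP}=\cl{PSPACE}$.
\end{cor}

\begin{proof}
The first claim follows from Theorem~\ref{thm:nexp}. For the second, apply
Theorem~\ref{thm:exp} with $\eps=1/(5d)$ and $M=2^{\lceil N^\eps\rceil}$.
\end{proof}

\begin{cor}\label{cor:cdcl}
Unless $\cl{EXP}=\cl{PSPACE}$, no protocol certifies the runs of a solver that is
resolution-based and width-efficient. This applies in particular to the CDCL solver
of Example~\ref{exa:cdcl}.
\end{cor}

\begin{proof}
Let $e$ be the constant from the definition of width-efficiency. Apply
Theorem~\ref{thm:exp} with $\eps=1/(10e)$, and set $t=2^{\lceil N^{1/5}\rceil}$. In
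the first case of that theorem, the solver succeeds with probability at least $1/2$
within $2^{(N^\eps\log N)^e}\le t$ steps. In the second case no run succeeds within
$t$ steps, as it would give $\len(\varphi)\le\poly(t,N)<2^{N^{1/4}}$. So the protocol
would solve an \cl{EXP}-hard problem.
\end{proof}

The generic protocol of~\cite{CEKK} convinces Verifier of the value of the last
formula of a run under a suitable arithmetisation. Suppose that it could be applied
to CDCL stopped after $t$ steps, with this value revealing whether the empty clause
has been derived. Then it would certify runs. By Corollary~\ref{cor:cdcl}, no choice
of arithmetisation achieves this unless $\cl{EXP}=\cl{PSPACE}$.

\section{An Exponential Trade-Off for Space and Depth}\label{sec:tradeoff}

\begin{thm}\label{thm:tradeoff}
For every integer $d\ge1$ and infinitely many $N$ there is a 7-CNF formula of size
$N$ that has a refutation of length $N^{O(d)}$, and for which every refutation of
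length at most $2^{N^{1/6}}$ has space and depth greater than $N^d$.
\end{thm}

The game is a walk down a pyramid, and the lower bound follows Cook's pebbling
argument~\cite{Cook}. The difficulty is that a single clause might speak about a
whole layer of the pyramid. To prevent this, every position carries a codeword of
its node, which is checked only at the very end.

\subsection{The pyramid game}

Let $K$ be a large power of two and let $h=K^{6d+3}$. A \emph{node} is a pair of
natural numbers whose sum, its \emph{height}, is at most $h$. We write nodes with
$\lambda=O(\log K)$ bits.

We use the code that concatenates Reed-Solomon with Hadamard, as in~\cite{AGHP}. Let
$\mathbb F$ be a field of characteristic two with $2K\lambda\le|\mathbb F|<4K\lambda$,
viewed also as a binary vector space, and let $p=|\mathbb F|^2$. Read the bits of a
node $\nu$ as the coefficients of a polynomial of degree less than $\lambda$, and put
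\[
E(\nu)=\bigl(\langle\nu(\alpha),\beta\rangle\bigr)_{\alpha,\beta\in\mathbb F}
\in\bits^p .
\]

\begin{lem}\label{lem:code}
For any values on a set of at least $p/K$ coordinates, at most $2K$ nodes $\nu$ have
these values in $E(\nu)$.
\end{lem}

\begin{proof}
Write the codewords as $\pm1$ vectors. Two distinct polynomials agree on at most a
fraction $1/(2K)$ of $\mathbb F$, so their codewords have inner product at most
$p/(2K)$. If $k$ codewords agree on $p/K$ coordinates, the squared norm of their sum
is at least $k^2p/K$ and at most $kp+k^2p/(2K)$. Hence $k\le2K$.
\end{proof}

A position is a triple $(\nu,z,v)$. Here $\nu$ is a node, $v\in\bits^p$ is the
\emph{payload}, and $z$ is a string of at most $\log p$ bits, which is empty unless
$\nu$ has height $h$. We identify a node $\nu$ with the position that has empty $z$
and payload $E(\nu)$. The game starts at the node $(0,0)$, and Refuter's bit is
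ignored.
\begin{itemize}
\item If $\nu$ has height less than $h$, the bit $c$ selects a coordinate of $\nu$ to
increment, giving $\nu'$, and the payload becomes $v\oplus E(\nu)\oplus E(\nu')$.
\item If $\nu$ has height $h$ and $|z|<\log p$, the bit $c$ is appended to $z$.
\item If $|z|=\log p$, the position loops. It is a goal if and only if
$v_z=E(\nu)_z$.
\end{itemize}
There are no other goals, and strings that encode no position loop. The \emph{error}
$v\oplus E(\nu)$ never changes during a play. So every play from the start reaches a
goal, and the cost of the game is $O(h^2+hp)$.

We implement the game as follows. From $\nu$, $z$ and $c$ alone, the circuit computes
the new node and string, a mask $\mu\in\bits^p$, and bits $e_i$ that indicate
$|z|=\log p$ and $z=i$. The payload enters only the output gates $v_i\oplus\mu_i$ and
the gates $v_i\wedge e_i$, from which the goal bit is obtained. Thus:
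\begin{center}
\emph{if $z$ is empty, flipping $v_i$ changes no gate except the two outputs for
$v_i$.}
\end{center}
We have $n=O(p)$ and $m=O(p\log K)$. This game is not guarded, and we will not need
Theorem~\ref{thm:main}(b).

\subsection{Narrow refutations need large space}

\begin{lem}\label{lem:space}
Let $G$ be the pyramid game. A refutation of $\Phi(G,K)$ that is narrow under some
restriction has space at least $(h-1)/(2K^2)$.
\end{lem}

\begin{proof}
Call a position $(\nu,z,v)$ \emph{spoiled} if its error has a one at some index that
begins with $z$. A spoiled position is not a goal, and for some $c$ its successor is
spoiled as well.

A \emph{path} is a sequence $Q=(\nu_0,\dots,\nu_h)$ of nodes that starts at $(0,0)$
and increments one coordinate in each step. A \emph{$Q$-state} is a state in which
every content is spoiled or is a node of $Q$. A clause \emph{covers} $Q$ if it has a
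witness that is a $Q$-state. In a $Q$-state we can assign any block and obtain a
$Q$-state again, unless that block is an active move block with content $\nu_h$: we
give inactive blocks a spoiled content, and choose $c$ so as to follow $Q$ or to
stay spoiled. Releasing blocks also preserves $Q$-states.

\smallskip\noindent\textbf{A critical moment.}
The empty clause covers every path. Let $\Mem_t$ be the first set of the refutation
in which every path is covered by some clause. Fix a path $Q$ that no clause of
$\Mem_{t-1}$ covers. The clause added in step $t$ covers $Q$, so it is not an axiom,
and it is the resolvent of two clauses of $\Mem_{t-1}$. We claim:
\begin{equation}\label{eq:star}
\text{every $Q$-state that is a witness for a clause of $\Mem_t$ has $\nu_h$ among
its contents.}
\end{equation}
Indeed, the clauses of $\Mem_{t-1}$ have no such witness at all. If the new clause
had one without $\nu_h$, then by Lemma~\ref{lem:step} one of its premises would cover
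$Q$.

\smallskip\noindent\textbf{Disjoint rays.}
For $1\le j<h$, let $Q_j$ follow $Q$ up to $\nu_j$ and from there always increment
the coordinate that $Q$ does not increment at $\nu_j$. Let $R_j$ be the set of nodes
of $Q_j$ after $\nu_j$. The nodes of $R_j$ keep one coordinate of $\nu_j$ fixed, and
this coordinate is larger in all later nodes of $Q$ and in all $R_{j'}$ with $j'>j$.
Hence the sets $R_j\cup\{\nu_j\}$ are pairwise disjoint.

Fix $j$, and a clause $C\in\Mem_t$ that covers $Q_j$. Among the $Q_j$-states that are
witnesses for $C$, choose one with the fewest active blocks whose content is not
spoiled. Some content lies in $R_j$. Otherwise the state would be a $Q$-state without
$\nu_h$, contrary to~\eqref{eq:star}.

Let $\Gamma$ be a connected component of the links that contains a block with content
in $R_j$. By (S1), every block has at most one incoming link. A directed path of
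links has length at most $K/4$, since its sources are assigned. So $\Gamma$ is a
tree, it branches only at move blocks, and it contains at most one move block,
because a directed path between two of them has at least $K$ links. The error is
constant on $\Gamma$, and hence zero. It follows that the contents of $\Gamma$ are at
most two consecutive nodes of $Q_j$, and so lie in $R_j\cup\{\nu_j\}$. As $j\ge1$,
the root is not in $\Gamma$.

\smallskip\noindent\textbf{The clause names a node.}
A \emph{register} of a block is the vector of payload variables of its content or,
for a move block, of one of its two outputs. The assigned blocks of $\Gamma$ have at
most $K/4+2\le K$ registers, and each holds $E(\nu)$ for some
$\nu\in R_j\cup\{\nu_j\}$.

Suppose that, for some $i\le p$, the clause $C$ mentions the $i$-th variable of none
of these registers. Flip the $i$-th payload bit in all contents and outputs of
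$\Gamma$. All these positions have empty $z$, so no other gate changes, and all
contents of $\Gamma$ become spoiled. The result is again a $Q_j$-state and a witness
for $C$, which contradicts minimality. Therefore $C$ mentions at least $p/K$
variables of one of the registers.

Say that a surviving clause \emph{names} $\nu$ if it mentions at least $p/K$ variables
of some register, and $E(\nu)$ falsifies all its literals over that register. We have
shown that each of the $h-1$ disjoint sets $R_j\cup\{\nu_j\}$ contains a node named
by a clause of $\Mem_t$. A surviving clause mentions at most $3K/4$ registers, so by
Lemma~\ref{lem:code} it names at most $2K^2$ nodes. Hence
$|\Mem_t|\ge(h-1)/(2K^2)$.
\end{proof}

\subsubsection*{Proof of Theorem~\ref{thm:tradeoff}.}
Let $\varphi=\Phi(G,K)$ for the pyramid game $G$, and let $N=|\varphi|$. Since
$p=O(K^2\log^2K)$, equation~\eqref{eq:size} gives $N=O(K^5\log^2K)$. So
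$N\le(K/4)^6$ for large $K$. By Theorem~\ref{thm:main}(a), $\varphi$ has a refutation
of length $K^{O(d)}=N^{O(d)}$.

A refutation of length at most $2^{N^{1/6}}\le2^{K/4}$ is narrow under some
restriction, by Lemma~\ref{lem:restrict}. By Lemma~\ref{lem:space} its space is at
least $(h-1)/(2K^2)>N^d+2$. If its depth is $D$, it can be carried out in space $D+2$
with the same clauses. That refutation is narrow too, and so $D>N^d$.\qed

\medskip
With suitable decisions and restarts, CDCL refutes these formulas in polynomial
time~\cite{PD}. A resolution procedure that stores at most $N^d$ clauses, or that
works in at most $N^d$ rounds of simultaneous resolution steps, needs exponential
time. The Davis-Putnam procedure is of the second kind.

\section{Conclusions}\label{sec:concl}

We have shown that the minimum length of resolution refutations is
\cl{NEXP}-complete, and \cl{EXP}-hard to approximate even very coarsely. As a
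consequence, single-prover certification of runs, which is possible for the
Davis-Putnam procedure, is impossible for CDCL with random decisions unless
$\cl{EXP}=\cl{PSPACE}$. Restricting the solver to small depth or small space makes
certification possible, but can slow it down exponentially.

It remains open whether some protocol proves unsatisfiability alone with a Prover
that is competitive with CDCL. An unconditional negative answer would imply
$\cl{P}\ne\cl{NP}$. A positive answer would, by Corollary~\ref{cor:ref} and unless
$\cl{EXP}=\cl{PSPACE}$, need a protocol in which Prover profits from a short
refutation without Verifier becoming convinced that one exists. We also leave open
whether the hardness results extend to stronger systems with known lower bounds, such
as polynomial calculus and cutting planes.

\end{document}
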